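# Resistance Balls and Tree Covers in Nearly-Linear Time for Complex Network Analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Electrical closeness and the Kirchhoff index are linear in the effective resistances, so the diagonal of the Laplacian's pseudoinverse determines them. Eccentricities, nearest neighbors and ball sizes are not of this kind. The usual tool for them is an embedding into high-dimensional Euclidean space, where the known $(1+\epsilon)$-approximation algorithms take nearly quadratic time.

We show that resistance metrics avoid this curse of dimensionality. For any weighted graph with $n$ vertices and $m$ edges, we compute two objects in time $\tilde O(m+n\epsilon^{-5})$. The first is a polylogarithmic number of vertex orderings such that every resistance ball is, up to a factor $1+\epsilon$ in its radius, a union of $\tilde O(\epsilon^{-5})$ intervals of one ordering. The second is a family of $\tilde O(\epsilon^{-4})$ trees that together approximate all resistances within $1+\epsilon$.

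As a consequence we obtain nearly-linear time $(1+\epsilon)$-approximations of all resistance eccentricities, the resistance diameter, nearest neighbors, distance-decay centralities, the minimum spanning tree of the metric, and the maximum hitting time. A polynomial dependence on $1/\epsilon$ is necessary under the Orthogonal Vectors conjecture. The main new ingredient is a packing bound for Green's functions, proved by following a single random walk.

## 1 Introduction

Effective resistance is a standard measure of distance in networks. For a graph $G=(V,E)$ with Laplacian $\mathbf L$, it is
$$r(u,v)=(\mathbf e_u-\mathbf e_v)^T\mathbf L^\dagger(\mathbf e_u-\mathbf e_v).$$
It is a metric, and it accounts for all routes between $u$ and $v$. Large networks have to be analyzed without writing down its $n^2$ values.

Angriman, Predari, van der Grinten and Meyerhenke [3] do this for electrical closeness and related measures on small-world graphs, by sampling spanning trees. They start from the identity $\sum_v r(u,v)=n\,\mathbf L^\dagger[u,u]+\operatorname{tr}(\mathbf L^\dagger)$, which reduces all row sums of the resistance matrix to one diagonal. This reduction relies on linearity. It does not say which vertices are closest to $u$, how many lie within a given resistance, or how far away the farthest one is. Measures of this nonlinear kind include resistance eccentricity [19] and harmonic resistance [7].

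The general tool for such questions is the embedding of Spielman and Srivastava [26], which represents resistances as squared distances in $O(\epsilon^{-2}\log n)$ dimensions. It answers any single query quickly, but searching among all pairs remains expensive. Euclidean algorithms for all nearest or farthest neighbors need time $n^{2-\operatorname{poly}(\epsilon)}$ [2]. Under the Strong Exponential Time Hypothesis (SETH), the exponent must tend to $2$ as $\epsilon\to0$, already for the bichromatic closest pair [23]. Shortest-path metrics have a similar barrier: approximating the diameter of a sparse graph within a factor below $3/2$ needs almost quadratic time under SETH [22].

**Contribution and Outline.** We show that neither barrier applies to effective resistance. Our results hold for all connected weighted graphs, with no assumption on diameter, expansion or degrees.

1. In time $\tilde O(m+n\epsilon^{-5})$ we compute a representation of all approximate resistance balls as unions of $\tilde O(\epsilon^{-5})$ intervals (Theorem 7).
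2. In the same time we compute a $(1+\epsilon)$-tree cover with $\tilde O(\epsilon^{-4})$ trees (Theorem 8). Thus every resistance metric is, up to $1+\epsilon$, the shortest-path metric of a graph of nearly-linear size.
3. There is a single vertex ordering in which every row of the resistance matrix is within $1+\epsilon$ of a step function with $\tilde O(\epsilon^{-10})$ steps (Theorem 9).

Section 4 derives the algorithms listed in the abstract and the lower bound. To our knowledge, no nearly-linear time $(1+\epsilon)$-approximation was known on general graphs for the resistance diameter, the eccentricities, nearest neighbors, the minimum spanning tree of the metric, or the maximum hitting time. All proofs are in Appendix A.

## 2 Preliminaries

### 2.1 Problem Description and Notation

The input is a simple connected undirected graph with conductances in $[1,W]$, together with $\epsilon\in(0,1)$. Hence $1/(nW)\le r(u,v)\le n$ for $u\ne v$. We write $B(u,t)=\{v:r(u,v)\le t\}$.

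We count operations on real numbers, and $\tilde O$ hides factors polylogarithmic in $nW/\epsilon$. "With high probability" (w.h.p.) means with probability at least $1-(nW/\epsilon)^{-c}$, for a constant $c$ of our choice. Subroutines are run with this failure probability even on small graphs.

An *interval* of an ordering is a set of consecutive vertices. A *step function* with $s$ steps is constant on each of $s$ intervals that partition its domain.

**Green's functions.** Let $C$ be a nonempty vertex set in a connected graph. Let $g_C$ be the inverse of the Laplacian with the rows and columns of $C$ removed, padded with zeros. It is symmetric, nonnegative and positive semidefinite. Let $h_C(u,x)$ be the probability that the random walk from $u$ first meets $C$ at $x$, where time $0$ counts. We use the following standard facts (see [20, Ch. 2]).

- **(G1)** For $v\notin C$, we have $g_C(u,v)=\Pr_u[\text{the walk visits }v\text{ before }C]\cdot g_C(v,v)$.
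- **(G2)** If $C\subseteq C'$, then $g_C(u,v)=g_{C'}(u,v)+\sum_{x\in C'\setminus C}h_{C'}(u,x)\,g_C(x,v)$. Moreover, $g_C-g_{C'}$ is positive semidefinite.
- **(G3)** The function $g_C(y,\cdot)$ is superharmonic at every vertex outside $C$.
- **(G4)** For $g=g_{\{c\}}$, the resistance between $u$ and $v$ is $g(u,u)+g(v,v)-2g(u,v)$.

**Subroutines.** We use three published algorithms.

**Fact 1.** *Each of the following can be computed w.h.p.*

*(a) [24] For $\mathbf b\perp\mathbf 1$, a vector $\tilde{\mathbf x}$ with $\|\tilde{\mathbf x}-\mathbf L^\dagger\mathbf b\|_{\mathbf L}\le\xi\|\mathbf L^\dagger\mathbf b\|_{\mathbf L}$, in time $\tilde O(m\log(1/\xi))$.*

*(b) [26] Points $Z_v\in\mathbb R^d$, with $d=\tilde O(1)$ and $r(u,v)\le\|Z_u-Z_v\|^2\le2r(u,v)$ for all $u,v$, in time $\tilde O(m)$.*

*(c) [14] For $S\subseteq V$ and $\xi\le1/2$, a graph on $S$ with $\tilde O(|S|\xi^{-2})$ edges whose Laplacian is spectrally within $e^{\pm\xi}$ of the Schur complement of $\mathbf L$ onto $S$, in time $\tilde O(m+n\xi^{-2})$.*

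The graph in (c) preserves all resistances inside $S$ up to $e^{\pm\xi}$. For $S=V$ it is an ordinary spectral sparsifier.

### 2.2 Related Work

**Resistance Estimation.** The resistances of prescribed pairs can be approximated by random projection [26] or by sparse Schur complements [14, 12]. On expanders, suitably normalized columns of $\mathbf L^\dagger$ have small $\ell_1$ norm, which allows sparse approximations and sketches [17, 15]. We apply this idea to each level of a multilevel decomposition.

Such decompositions underlie block Cholesky solvers [16, 24] and the compression of Green's functions of elliptic operators [25]. Li and Yang [18] use sparse regularized potentials to count spanning trees. Partitions into parts of small resistance diameter are studied in [1, 21]. None of these works searches among all pairs.

**Proximity Problems.** Lu et al. [19] approximate resistance eccentricities from an approximate convex hull of the embedding. Their running time depends on the size of this hull, which can be linear in $n$. Sums of smooth, polynomially decaying kernels can be estimated in any Euclidean space [5], but this does not cover maxima or ball sizes.

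**Tree Covers and Orderings.** Small $(1+\epsilon)$-tree covers are known for low-dimensional Euclidean [4], doubling [6] and planar [10] metrics. Resistance metrics need be neither doubling nor planar.

Several of our steps adapt known techniques. The nested boxes and double stars follow well-separated pair decompositions [8] and dumbbell trees [4]. The shifted grids are from Chan [9], the recovery of large entries is from Cormode and Muthukrishnan [13], and the reweighting in Theorem 9 is from Chazelle and Welzl [11]. Lemma 5 replaces the volume argument on which the geometric constructions depend.

## 3 Approximation Algorithm

### 3.1 Overview

We treat each distance scale $\rho$ separately and aim for additive error $\epsilon\rho$. With $d$ from Fact 1(b), put
$$\Delta=36\,d(d+1)^2\rho,\qquad \eta=\frac{\epsilon\rho}{3\Delta}.$$
Then $1/\eta=\tilde O(1/\epsilon)$. The algorithm has four steps.

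1. Partition $V$ into *cells* of resistance diameter at most $\Delta$, and replace each cell by a sparse graph on its own vertices.
2. In each cell, sample nested sets of terminals. They express every row of the Green's function as a nearly sparse combination of functions $f_x$, one for each terminal $x$.
3. Merge vertices on which these functions nearly agree. This gives an ordering in which every $f_x$ is close to a step function with few steps.
4. Combine the step functions to obtain the rows of the resistance matrix.

The first step is provided by the following lemma.

**Lemma 2.** *In time $\tilde O(m+n\eta^{-2})$ one can compute w.h.p. $d+1$ partitions of $V$, and a graph $H_S$ on each cell $S$, with these properties.*

*(a) For each $u$ we know a partition in which the cell of $u$ contains $B(u,\rho)$.*

*(b) $H_S$ has $\tilde O(|S|\eta^{-2})$ edges. Its resistances are at most $\Delta$ and differ from those of $G$ by at most $\eta\Delta$.*

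### 3.2 Green's Function Approximation by Terminal Sampling

Fix a cell $S$ with $N\ge2$ vertices; singleton cells are trivial. Let $H$ be $H_S$ with all conductances multiplied by $\Delta$, so that its resistances $r_H$ are at most $1$. Choose a root $c\in S$ and let $g=g_{\{c\}}$. By (G1), (G2) and (G4), all values of $g_C$ with $c\in C$ lie in $[0,1]$.

**Sampling terminals.** Let $\ell=\lceil\log_2N\rceil$, $p_i=2^{i-\ell}$ and $k=\Theta(\log(nW/\epsilon))$. Start with $C_0=\{c\}$. For $i=1,\dots,\ell$, obtain $C_i$ from $C_{i-1}$ by adding $k$ independent random sets, each containing every vertex independently with probability $p_i$. Thus $C_\ell=S$.

Write $F_i=C_i\setminus C_{i-1}$ and $g_i=g_{C_i}$. We use $F_{\le i}$ and $F_{>i}$ for the corresponding unions. For $x\in F_i$ define
$$a_x(u)=h_{C_i}(u,x),\qquad f_x(v)=g_{i-1}(x,v).$$
Since $g_\ell=0$, repeated use of (G2) gives
$$g_i(u,v)=\sum_{x\in F_{>i}}a_x(u)f_x(v)\qquad(0\le i\le\ell).\tag{1}$$
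We fix the parameters
$$\Lambda=24k\ell,\qquad\tau=\frac{\eta}{200\Lambda^2},\qquad\sigma=4\Lambda\tau .$$

**Lemma 3.** *W.h.p., every $v\in S$ satisfies $\sum_xa_x(v)\le\Lambda$ and $\sum_xf_x(v)\le\Lambda$.*

From now on we assume that this event holds. Each vertex then has few large coefficients, and we can find them.

**Lemma 4.** *In time $\tilde O(N\eta^{-3})$ one can compute w.h.p. nonnegative values $\tilde f_x(v)$, stored sparsely, such that*
$$|\tilde f_x(v)-f_x(v)|\le\tau,\qquad \tilde f_x(v)\le2f_x(v),\qquad \tilde f_x(v)\ne0\ \Rightarrow\ f_x(v)\ge\tau/2 .$$
*The same holds for values $\tilde a_x(v)$ approximating $a_x(v)$. In particular, each $v$ has at most $2\Lambda/\tau$ nonzero values of either kind.*

**Merging boxes.** We maintain a partition of $S$ into *boxes*, each with a *leader*. Initially all boxes are singletons. We process the levels in the order $i=\ell,\dots,1$. At level $i$, each $x\in F_i$ starts with an empty list $U_x$, and we scan the current leaders $u$.

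Suppose there are $x\in F_i$ with $\tilde f_x(u)\neq0$ and $z\in U_x$ such that
$$|\tilde f_y(u)-\tilde f_y(z)|\le3\tau\quad\text{for all }y\in F_{\le i}.\tag{2}$$
Then the box of $u$ is appended to the box of $z$, and $u$ ceases to be a leader. Otherwise $u$ remains a leader and is added to $U_x$ for every $x\in F_i$ with $\tilde f_x(u)\ne0$.

The boxes present after level $i$ are the *level-$i$ boxes*. Let $z_i(v)$ be the leader of the one containing $v$. A vertex changes leader at most once per level, and condition (2) at any level $j\ge i$ covers all of $F_{\le i}$. Therefore
$$|f_y(v)-\tilde f_y(z_i(v))|\le(3\ell+1)\tau\le\sigma\qquad(y\in F_{\le i}).\tag{3}$$
Boxes are stored as lists, and merging concatenates them. Concatenating the final boxes gives an ordering of $S$ in which every box of every level is an interval.

### 3.3 Algorithm Analysis

Sparsity alone would not suffice, because sparse vectors can still have exponentially many patterns. The next lemma uses the fact that the $f_y$ are superharmonic.

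**Lemma 5 (Packing).** *Let $x\in F_i$ and $U\subseteq S$. Suppose that $f_x(u)\ge\tau/2$ for all $u\in U$, and that any two distinct $u,u'\in U$ satisfy $|f_y(u)-f_y(u')|\ge\tau$ for some $y\in F_{\le i}$. Then $|U|\le6\Lambda/\tau^3$. In particular, $|U_x|\le6\Lambda/\tau^3$.*

The proof starts a random walk at $x$. The walk visits a fraction $\tau/2$ of $U$ in expectation, and between two such visits some $f_y$ has to change. Each $f_y$ is a bounded supermartingale along the walk, so Lemma 3 limits the total number of changes.

**Proposition 6.** *For a given scale $\rho$, one can compute w.h.p., in time $\tilde O(m+n\epsilon^{-5})$, the partitions of Lemma 2 and an ordering of every cell $S$. For each $u\in S$ one also obtains a step function $\hat r(u,\cdot)$ on $S$, with $\tilde O(\epsilon^{-5})$ steps, such that $|\hat r(u,v)-r(u,v)|\le\epsilon\rho$ for all $v\in S$.*

Running this at all scales gives the main result.

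**Theorem 7.** *For every connected weighted graph, one can compute in time $\tilde O(m+n\epsilon^{-5})$ a polylogarithmic number of orderings of $V$ and a data structure with the following property, w.h.p. Given any $u\in V$ and $t\ge0$, it returns in time $\tilde O(\epsilon^{-5})$ a list of $\tilde O(\epsilon^{-5})$ disjoint intervals of one ordering, whose union $\tilde B(u,t)$ satisfies*
$$B(u,t)\subseteq\tilde B(u,t)\subseteq B(u,(1+\epsilon)t).$$

### 3.4 Generalizations

**Tree Covers.** Consider a tree with nonnegative edge lengths whose vertex set contains $V$. It need not be a subgraph of $G$. We call it *dominating* if $\operatorname{dist}_T(u,v)\ge r(u,v)$ for all $u,v\in V$.

**Theorem 8.** *In time $\tilde O(m+n\epsilon^{-5})$ one can compute w.h.p. $\tilde O(\epsilon^{-4})$ dominating trees, each with $O(n)$ vertices, such that $\min_T\operatorname{dist}_T(u,v)\le(1+\epsilon)\,r(u,v)$ for all $u,v\in V$.*

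Gluing the trees along $V$ gives a graph with $\tilde O(n\epsilon^{-4})$ edges. By the triangle inequality for $r$, its shortest-path distances on $V$ lie between $r$ and $(1+\epsilon)r$.

**A Single Ordering.** The orderings of Theorem 7 can be replaced by one. We prove only its existence.

**Theorem 9.** *Every connected weighted graph has a vertex ordering in which, for every $u$, the function $r(u,\cdot)$ is within a factor $1+\epsilon$ of a step function with $\tilde O(\epsilon^{-10})$ steps.*

## 4 Applications and Hardness

**Corollary 10.** *Each of the following can be computed w.h.p. in time $\tilde O(m+n\epsilon^{-6})$.*

*(a) All eccentricities $\max_vr(u,v)$ within a factor $1+\epsilon$, and hence the resistance diameter and radius.*

*(b) For every $u$, a set of $\kappa$ other vertices whose resistance to $u$ is at most $1+\epsilon$ times that of the $\kappa$-th nearest. This takes additional time $O(n\kappa)$.*

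*(c) Given weights $w_v\ge0$ and a monotone function $\varphi$, a value $\sum_{v\ne u}w_v\varphi_{uv}$ for every $u$, where $\varphi_{uv}$ lies between $\varphi(r(u,v)/(1+\epsilon))$ and $\varphi((1+\epsilon)r(u,v))$.*

*(d) A spanning tree of the metric $(V,r)$ of length at most $1+\epsilon$ times the minimum.*

*(e) The maximum expected hitting time of the random walk, within a factor $1+\epsilon$.*

In (c), the choice $\varphi(t)=t$ gives electrical closeness, $\varphi(t)=1/t$ gives harmonic centrality, and threshold functions give ball sizes.

The Orthogonal Vectors (OV) conjecture, which follows from SETH, concerns two sets of $N$ Boolean vectors of polylogarithmic dimension. It asserts that no randomized algorithm can decide in time $N^{2-\Omega(1)}$ whether some vector of the first set is orthogonal to some vector of the second.

**Proposition 11.** *Under the OV conjecture, no algorithm approximates the resistance diameter within $1+\epsilon$ in time $m^{1+o(1)}\epsilon^{-\gamma}$ for a constant $\gamma<1/2$, even if $W$ is polynomial in $n$.*

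## 5 Conclusions

Up to a factor $1+\epsilon$, the whole resistance metric of a graph has a description of nearly-linear size that can be searched efficiently and built in nearly-linear time. This extends fast electrical network analysis from row sums to maxima, minima and arbitrary monotone row statistics.

The results are asymptotic, and we report no experiments. For row sums alone, existing methods have a better dependence on $\epsilon$. The exponent of $1/\epsilon$ for the diameter lies between $1/2$ and $6$, and determining it is open. It is also open whether the number of trees in Theorem 8 can be made independent of $n$ and $W$.

## A Algorithmic Details and Omitted Proofs

### A.1 Proof of Lemma 2

Compute the points $Z_v$ of Fact 1(b) and put $\delta=\sqrt{2\rho}$. For $j=0,\dots,d$, let grid $j$ have its hyperplanes at the positions $3\delta\,(j+(d+1)\mathbb Z)$ in every coordinate. The cells of partition $j$ are the vertex sets of the nonempty half-open cubes of this grid.

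Each coordinate of $Z_u$ is within distance $\delta$ of at most one multiple of $3\delta$. So for at least one of the $d+1$ grids, $Z_u$ has distance more than $\delta$ from every hyperplane. Every $v\in B(u,\rho)$ satisfies $\|Z_u-Z_v\|\le\delta$ and therefore lies in the same cube. This proves (a).

A cube has squared diameter $9d(d+1)^2\delta^2=\Delta/2$. Hence resistances inside a cell are at most $\Delta/2$.

For each partition, arrange the cells as the leaves of a balanced binary tree. Apply Fact 1(c) first with $S=V$. Then, at every other node, apply it to the graph of the parent, taking as $S$ the union of the cells below the node. Use accuracy $\eta/(1+\lceil\log_2n\rceil)$ throughout.

The vertex sets at each depth are disjoint, so the total time is $\tilde O(m+n\eta^{-2})$. At a leaf, resistances are preserved up to $e^{\pm\eta}$. Since $\eta\le1/2$, they are at most $\Delta$ and have additive error at most $(e^\eta-1)\Delta/2\le\eta\Delta$. ∎

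### A.2 Proof of Lemma 3

On each level, the values $a_x(v)$ are probabilities of disjoint events. Hence $\sum_xa_x(v)\le\ell\le\Lambda$.

For the second bound, we first show that w.h.p.
$$\sum_{y\in S}g_i(v,y)\le2/p_i\qquad\text{for all $v$ and $i$}.\tag{4}$$
For $i=0$ the sum is at most $N\le1/p_0$.

For $i\ge1$, let $A$ be one of the $k$ sets sampled at level $i$. By (G1), $\sum_yg_{C_0\cup A}(v,y)$ is at most the expected number of distinct vertices that the walk from $v$ visits before meeting $A$. The $j$-th distinct vertex of the walk is counted only if the first $j$ all lie outside $A$. Averaged over $A$, the sum is therefore at most $\sum_{j\ge1}(1-p_i)^j\le1/p_i$.

By Markov's inequality, the sum is at most $2/p_i$ with probability at least $1/2$. By (G2), $g_i\le g_{C_0\cup A}$ entrywise for each of the $k$ independent sets $A$. So (4) fails for a given pair $(v,i)$ with probability at most $2^{-k}$.

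Now condition on $C_{i-1}$, and assume that (4) holds at level $i-1$. The sum $\sum_{x\in F_i}g_{i-1}(x,v)$ is bounded by a sum of independent variables in $[0,1]$, one for each vertex and each sampled set. Their total mean is at most $kp_i\cdot2/p_{i-1}=4k$. By Chernoff's bound, the sum exceeds $24k$ with probability at most $2^{-24k}$. A union bound and summation over the $\ell$ levels finish the proof. ∎

### A.3 Proof of Lemma 4

Let $M(v,x)$ denote either $f_x(v)$ or $a_x(v)$. This matrix is nonnegative, and its row sums are at most $\Lambda$.

**Summing a set of columns.** Let $X$ be a set of columns. We have $\sum_{x\in X}f_x=\sum_ig_{i-1}\mathbf 1_{X\cap F_i}$. Likewise, $\sum_{x\in X}a_x$ is the sum over $i$ of the harmonic extensions of $\mathbf 1_{X\cap F_i}$ from $C_i$. Each term is obtained from one Laplacian system, after identifying the boundary vertices.

The error of an approximate solution vanishes at $c$, and $r_H\le1$. Each entry of the error is therefore at most its energy norm. The exact solutions have energy polynomial in $nW/\epsilon$: at most $N^2$ in the first case, and at most the total conductance of $H$ in the second. So Fact 1(a) computes $M\mathbf 1_X$ with entrywise error $\tau/100$ in time $\tilde O(N\eta^{-2})$.

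**Recovering large entries.** Repeat the following $\Theta(k)$ times. Assign the columns uniformly at random to $\lceil100\Lambda/\tau\rceil$ buckets. Compute $M\mathbf 1_X$ for every bucket $X$. For every bit position of the column index, do the same for the subset of $X$ on which this bit is $1$.

Call a repetition *clean* for $(v,x)$ if the other columns in the bucket of $x$ contribute at most $\tau/10$ to row $v$. By Markov's inequality this has probability at least $9/10$. So w.h.p. every pair has a clean repetition.

For each row, repetition and bucket, form a candidate index. Its bit is $1$ exactly when the corresponding subset has more than half of the computed bucket sum. Discard indices that are not columns. If $M(v,x)\ge\tau$, a clean repetition produces the candidate $x$.

Estimate each candidate by its smallest computed bucket sum over all repetitions. This estimate lies in $[M(v,x)-0.01\tau,\ M(v,x)+0.11\tau]$. Keep it if it is at least $3\tau/4$, and set all other entries to zero. The three stated inequalities follow.

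We computed $\tilde O(1/\tau)$ products, so the time is $\tilde O(N\eta^{-3})$. ∎

### A.4 Proof of Lemma 5

Let $(M_j)$ be any supermartingale with values in $[0,1]$ and deterministic $M_0$. Since $M_j\le1$ and the conditional expectation of $M_j-M_{j+1}$ is nonnegative,
$$\begin{aligned}\mathbb E(M_{j+1}-M_j)^2&=\mathbb E[M_{j+1}^2-M_j^2]+2\,\mathbb E[M_j(M_j-M_{j+1})]\\&\le\mathbb E[M_{j+1}^2-M_j^2]+2\,\mathbb E[M_j-M_{j+1}].\end{aligned}$$
Summing over $j<J$ and using $M_J^2\le2M_J$ gives
$$\mathbb E\sum_{j<J}(M_{j+1}-M_j)^2\le2M_0.\tag{5}$$

Run the random walk $(X_t)$ on $H$ from $x$ until the time $T$ at which it meets $C_{i-1}$. Let $\nu$ be the number of distinct vertices of $U$ visited before $T$. By (G1), each $u\in U$ is visited with probability $f_x(u)/g_{i-1}(u,u)\ge\tau/2$. Thus $\mathbb E\nu\ge|U|\tau/2$.

Put $T_0=0$. For $1\le j\le|U|$, let $T_j$ be the time at which the walk first visits its $j$-th distinct vertex of $U$, or $T$ if $\nu<j$. These are nondecreasing stopping times.

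Let $y\in F_{i'}$ with $i'\le i$. By (G3), $f_y$ is superharmonic outside $C_{i'-1}$, and hence outside the larger set $C_{i-1}$. By optional stopping, $f_y(X_{T_j})$ is a supermartingale in $j$ with values in $[0,1]$. Now (5) and Lemma 3 give
$$\mathbb E\sum_{j<|U|}\ \sum_{y\in F_{\le i}}\big(f_y(X_{T_{j+1}})-f_y(X_{T_j})\big)^2\le2\sum_yf_y(x)\le2\Lambda .$$
By the separation assumption, each index $j$ with $1\le j<\nu$ contributes at least $\tau^2$. Therefore $|U|\tau/2\le\mathbb E\nu\le1+2\Lambda/\tau^2$, and so $|U|\le6\Lambda/\tau^3$.

Finally, consider $U_x$. Every member has $\tilde f_x\neq0$, hence $f_x\ge\tau/2$. When a member was inserted, it violated (2) against every earlier member. Any two members thus differ by more than $3\tau$ in some $\tilde f_y$, and by more than $\tau$ in $f_y$. So the bound applies to $U_x$. ∎

### A.5 Proofs of Proposition 6 and Theorem 7

**Merging time.** At each level, a leader inspects at most $2\Lambda/\tau$ lists, each of length at most $6\Lambda/\tau^3$. One test of (2) takes time $\tilde O(1/\tau)$. The total for a cell is $\tilde O(N\eta^{-5})$.

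**Rows of the Green's function.** For $x\in F_i$ define $\hat f_x(v)=\tilde f_x(z_i(v))$. This function is constant on level-$i$ boxes. It vanishes on all of them except those whose leader is in $U_x$. By Lemma 5, it is a step function with $\tilde O(\eta^{-3})$ steps.

Put $\hat g(u,v)=\sum_x\tilde a_x(u)\hat f_x(v)$. For fixed $u$, this is a sum of $\tilde O(1/\eta)$ such functions, so it has $\tilde O(\eta^{-4})$ steps. We compute it by sorting the endpoints. By (1), (3) and Lemmas 3 and 4,
$$\begin{aligned}|\hat g(u,v)-g(u,v)|&\le\sum_x|\tilde a_x(u)-a_x(u)|\,f_x(v)+\sum_x\tilde a_x(u)\,|\hat f_x(v)-f_x(v)|\\&\le\tau\Lambda+2\Lambda\sigma\le\eta/20 .\end{aligned}$$

**Rows of the resistance matrix.** Let $b(v)$ be $\hat g(v,v)$ rounded to the nearest multiple of $\eta$. By (G4),
$$\big|\hat g(u,u)+b(v)-2\hat g(u,v)-r_H(u,v)\big|\le\eta .$$
The function $b$ takes $O(1/\eta)$ values. Sort the ordering stably by $b$. Each old interval splits into $O(1/\eta)$ intervals, which we locate by binary search. So
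$$\hat r(u,v)=\Delta\big(\hat g(u,u)+b(v)-2\hat g(u,v)\big)$$
has $\tilde O(\eta^{-5})$ steps as a function of $v$. By Lemma 2(b), it differs from $r(u,v)$ by at most $2\eta\Delta\le\epsilon\rho$. The cell sizes in each partition sum to $n$, which gives the running time and proves Proposition 6.

**All scales.** Apply Proposition 6 with accuracy $\epsilon/4$ to every power of two $\rho\in[1/(nW),2n]$. For each partition, concatenate the orderings of its cells.

A query with $t<1/(nW)$ returns $\{u\}$, and one with $t\ge n$ returns $V$. Otherwise choose $\rho$ with $\rho/2<t\le\rho$, and take a cell $S\supseteq B(u,\rho)$ as in Lemma 2(a). Return the steps of $\hat r(u,\cdot)$ whose value is at most $t+\epsilon t/2$. The additive error is at most $\epsilon\rho/4\le\epsilon t/2$, so both inclusions of Theorem 7 hold. ∎

### A.6 Proof of Theorem 8

We work in one cell, with the notation of Section 3.2. Regard $S$ as the only level-$0$ box, with leader $c$. For $i\ge1$, call two level-$i$ boxes *adjacent* if their leaders lie in a common list $U_x$ with $x\in F_i$. The two boxes may coincide. The level-$0$ box is adjacent to itself.

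**Claim.** *Let $i$ be the largest level at which the boxes of $u$ and $v$ are adjacent. Then $g_i(u,v)\le3\ell\sigma$.*

Fix a level $j>i$. For each $x\in F_j$, at least one of $z_j(u)$ and $z_j(v)$ is not in $U_x$. By (3), $\min\{f_x(u),f_x(v)\}\le\sigma$.

Let $M$ be the restriction of $g_{j-1}$ to $F_j\times F_j$, and put $\alpha=(a_x(u))_{x\in F_j}$ and $\beta=(a_x(v))_{x\in F_j}$. By (G2), $f_x(u)=(M\alpha)_x$ and $f_x(v)=(M\beta)_x$. So level $j$ contributes $\alpha^TM\beta$ to (1).

Let $X=\{x\in F_j:(M\beta)_x\le\sigma\}$ and $Y=F_j\setminus X$. Then $(M\alpha)_x\le\sigma$ on $Y$. With subscripts denoting restriction,
$$\alpha^TM\beta=\alpha_X^TM\beta+\alpha_Y^TM\beta_Y+\alpha_Y^TM\beta_X .$$
All entries are nonnegative, and $\alpha$ and $\beta$ each sum to at most $1$. So the first two terms are at most $\sigma$, and so are $\alpha_Y^TM\alpha_Y$ and $\beta_X^TM\beta_X$. Since $M$ is positive semidefinite, Cauchy–Schwarz bounds the third term by $\sigma$ as well. Summing over $j$ proves the claim.

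**Double stars.** Put $q_i=g-g_i$ and $Q_i(u,v)=q_i(u,u)+q_i(v,v)-2q_i(u,v)$. By (G2), $Q_i\ge0$. By (G4),
$$r_H(u,v)+2g_i(u,v)=Q_i(u,v)+g_i(u,u)+g_i(v,v).\tag{6}$$
The kernel $q_i(u,v)=\sum_{x\in F_{\le i}}a_x(u)f_x(v)$ is symmetric. By (3), replacing one argument by its level-$i$ leader changes it by at most $2\sigma\Lambda$. Hence replacing $u$ and $v$ by their leaders changes $Q_i(u,v)$ by at most $16\sigma\Lambda$.

Each level-$i$ box is adjacent to $\tilde O(\eta^{-4})$ boxes, by Lemmas 4 and 5. Greedy edge coloring splits the adjacent pairs of distinct boxes into $\tilde O(\eta^{-4})$ matchings. We use at least one matching per level, possibly empty.

For each level $i$ and each matching, build a forest as follows. Give every box a new center, and join each $v$ to the center of its box by an edge of length $g_i(v,v)$. Join the centers of matched boxes, with leaders $z$ and $z'$, by an edge of length $Q_i(z,z')$.

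We evaluate these lengths with $\tilde a$ and $\tilde f$ in place of $a$ and $f$, replacing negative results by zero. Each sum of products $a_xf_x$ then has error at most $3\Lambda\tau$, and a path between two leaves involves at most six such sums. By (6), distinct $u,v$ in one component have distance within
$$e=16\sigma\Lambda+18\Lambda\tau\le82\Lambda^2\tau$$
of $r_H(u,v)+2g_i(u,v)$.

Add $e/2$ to every leaf edge. Now all distances within a component are at least $r_H$. By the claim, each pair $u,v$ has a forest in which its distance is at most
$$r_H(u,v)+6\ell\sigma+2e\le r_H(u,v)+\eta .$$

**Assembling the trees.** Multiply all lengths by $\Delta$, and add $\eta\Delta/2$ to every leaf edge. By Lemma 2(b), distances within components are now at least $r$. Each pair in the cell has a forest with distance at most $r+3\eta\Delta=r+\epsilon\rho$.

For each partition and each index $j$, take the union of the $j$-th forests of its cells. Attach every component, and every vertex not yet covered, to a new root by an edge of length $n$. The result is a dominating tree.

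Do this with accuracy $\epsilon/2$ for all scales used in Theorem 7. A pair with $\rho/2<r(u,v)\le\rho$ shares a cell at scale $\rho$, so some tree has error at most $\epsilon\rho/2\le\epsilon\,r(u,v)$. There are $\tilde O(\epsilon^{-4})$ trees, and each edge length takes time $\tilde O(1/\epsilon)$ to evaluate. ∎

### A.7 Proof of Theorem 9

Let $\gamma=\Theta(\epsilon/\log n)$, with a sufficiently small constant. Say that $y$ *cuts* the pair $\{v,v'\}$ if one of $r(y,v)$ and $r(y,v')$ exceeds the other by a factor greater than $1+4\gamma$.

**Claim.** *There is $P=\tilde O(\gamma^{-10})$ such that, for every nonempty $Y\subseteq V$, the set $V$ splits into at most $P|Y|$ classes, and no $y\in Y$ cuts a pair inside a class.*

Make each member of $Y$ a class of its own. For $v\notin Y$, let $\rho$ be the power of two with $\rho/2<\min_{y\in Y}r(y,v)\le\rho$. Use Proposition 6 at scale $\rho/\gamma$ with accuracy $\gamma^2$, so that the additive error is $\gamma\rho$. Choose a cell $S\supseteq B(v,\rho/\gamma)$.

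The class of $v$ is determined by $\rho$, the partition, the cell, and the maximal interval around $v$ on which all $\hat r(y,\cdot)$ with $y\in Y\cap S$ are constant. Every cell used meets $Y$. Each $y$ contributes $\tilde O(\gamma^{-10})$ steps in each of polylogarithmically many partitions. This bounds the number of classes.

Let $v$ and $v'$ be in the same class. For $y\in Y\cap S$, the two resistances exceed $\rho/2$ and differ by at most $2\gamma\rho$, so $y$ does not cut the pair. Applying this to the member of $Y$ nearest to $v$ gives $r(v,v')\le3\rho$. For $y\in Y\setminus S$, both resistances exceed $\rho/\gamma$ and differ by at most $3\rho$. This proves the claim.

**Finding a rarely cut pair.** Give the vertices arbitrary positive weights. We show that any $K\ge2$ vertices contain a pair that is cut by only an $O(P\log n/K)$ fraction of the total weight.

This is trivial if $K\le2P$. Otherwise let $Y$ consist of $s=\lfloor(K-1)/P\rfloor$ independent samples, drawn in proportion to the weights. By a union bound, with positive probability $Y$ cuts every pair that is cut by a fraction greater than $3\ln n/s$. By the claim, two of the $K$ vertices share a class, so $Y$ does not cut them.

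**Building a shallow tree.** Start with all weights equal to $1$ and with every vertex a root. A round that begins with $K\ge2$ roots performs $\lceil K/4\rceil$ steps. Each step chooses a rarely cut pair among the roots not yet used in this round, of which there are at least $\max\{2,K/2\}$. It makes one of the two the parent of the other, and doubles the weight of every vertex that cuts the pair.

A round multiplies the total weight by at most $e^{O(P\log n)}$. After $O(\log n)$ rounds we have a single tree of depth $O(\log n)$. A vertex that cuts $q$ tree edges has weight $2^q$. Hence $q=O(P\log^2n)$ for every vertex.

Order $V$ by a preorder traversal of this tree. Deleting the $q$ edges cut by $u$ leaves components that together form at most $2q+1$ intervals. On each component, $r(u,\cdot)$ varies by a factor of at most $(1+4\gamma)^{O(\log n)}\le1+\epsilon$. ∎

### A.8 Proof of Corollary 10

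It suffices to achieve error $O(\epsilon)$ and then rescale $\epsilon$. Put $t_j=(1+\epsilon)^j/(3nW)$ for $0\le j\le J$, where $J=\tilde O(1/\epsilon)$ is the first index with $t_J\ge n$. Compute all sets $\tilde B_j(u)=\tilde B(u,t_j)$. Together they consist of $\tilde O(n\epsilon^{-6})$ intervals. Note that $\tilde B_0(u)=\{u\}$ and $\tilde B_J(u)=V$.

**(a)** Let $j$ be the first index with $|\tilde B_j(u)|=n$. The eccentricity of $u$ lies in $(t_{j-1},(1+\epsilon)t_j]$.

**(b)** Let $j$ be the first index with $|\tilde B_j(u)|>\kappa$, and list $\kappa$ of its members other than $u$. The $\kappa$-th smallest resistance exceeds $t_{j-1}$, while all listed resistances are at most $(1+\epsilon)t_j$.

**(c)** Using prefix sums along each ordering, compute
$$\varphi(t_J)\,w(V\setminus\{u\})+\sum_{j<J}\big(\varphi(t_j)-\varphi(t_{j+1})\big)\,w\big(\tilde B_j(u)\setminus\{u\}\big).$$
Fix $v\ne u$. Let $j_0$ be the first index with $(1+\epsilon)t_j\ge r(u,v)$, and let $j_1$ be the first with $t_j\ge r(u,v)$. Then $v\in\tilde B_j(u)$ for all $j\ge j_1$ and for no $j<j_0$. The differences of $\varphi$ all have the same sign, so the coefficient of $w_v$ lies between $\varphi(t_{j_0})$ and $\varphi(t_{j_1})$. Both $t_{j_0}$ and $t_{j_1}$ are within a factor $1+\epsilon$ of $r(u,v)$.

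**(d)** For each $j$ we create edges with label $t_j$. At the start of each $j$, all gaps between consecutive vertices of each ordering are unmarked. For every interval of every $\tilde B_j(u)$, join $u$ to the first vertex of the interval. For every unmarked gap inside the interval, also join $u$ to the vertex after the gap, and mark the gap.

The two sides of a marked gap are always connected by edges with label $t_j$. Hence these edges connect every pair at resistance at most $t_j$. Each of them has resistance at most $(1+\epsilon)t_j$, and there are $\tilde O(n\epsilon^{-5})$ of them.

Run Kruskal's algorithm on the labels. The $i$-th smallest label it selects is at most $1+\epsilon$ times the $i$-th smallest edge length of an optimal tree. The result is a $(1+\epsilon)^2$-approximation.

**(e)** Let $\deg$ denote the weighted degree, let $\operatorname{vol}=\sum_x\deg(x)$, and put $s(u)=\sum_x\deg(x)\,r(u,x)$. By Tetali's formula [27], the expected hitting time from $u$ to $v$ is
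$$\tfrac12\big(\operatorname{vol}\cdot r(u,v)+s(v)-s(u)\big).$$
Let $D$ be the resistance diameter. The maximum hitting time is at least $\operatorname{vol}\cdot D/2$. Part (c) gives estimates $\tilde s$ with additive error at most $\epsilon\operatorname{vol}\cdot D$.

Using range-maximum queries, maximize $\tfrac12(\operatorname{vol}\cdot t_j+\tilde s(v)-\tilde s(u))$ over all $u$, all $j$, and all $v\notin\tilde B_j(u)$. Every such triple has $t_j<r(u,v)$. Conversely, each pair $u\ne v$ occurs with some $t_j\ge r(u,v)/(1+\epsilon)^2$. The result therefore has additive error $O(\epsilon\operatorname{vol}\cdot D)$. ∎

### A.9 Proof of Proposition 11

Take an OV instance with two sets of $N$ vectors. Add coordinates private to each set, so that all vectors have the same number $s=N^{o(1)}$ of ones and any two vectors of the same set intersect. Inner products between the two sets are unchanged. Put $\lambda=1/(4Ns)$.

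The graph has a vertex for every vector, a vertex for every coordinate, and a ground vertex $o$. Join each vector to each coordinate in its support with conductance $\lambda$. Join all vertices to $o$, choosing the conductances so that vectors have weighted degree $1$ and coordinates have weighted degree $2$. These ground conductances are at least $3/4$ and $3/2$, respectively. By the triangle inequality through $o$, every resistance that involves $o$ or a coordinate is at most $2$.

Let $\mathbf X$ be the matrix whose rows are the $2N$ vectors, and put $\mathbf P=\lambda^2\mathbf X\mathbf X^T/2$. Eliminating the coordinates shows that $g_{\{o\}}$, restricted to the vectors, equals $(\mathbf I-\mathbf P)^{-1}$.

The entries of $\mathbf P$ are at most $\lambda^2s/2$, and its row sums are at most $\lambda/4$. Hence the entries of $\mathbf P^2+\mathbf P^3+\cdots$ lie in $[0,\lambda^2/16]$. By (G4), distinct vectors $u,v$ satisfy
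$$\big|r(u,v)-2-\lambda^2\big(s-\langle u,v\rangle\big)\big|\le\lambda^2/8 .$$
So the diameter is at least $2+\lambda^2(s-\tfrac18)$ if an orthogonal pair exists, and at most $2+\lambda^2(s-\tfrac78)$ otherwise.

An approximation with $\epsilon=\lambda^2/10=N^{-2-o(1)}$ distinguishes the two cases. The graph has $N^{1+o(1)}$ edges, and after scaling, its conductances lie in $[1,N^{1+o(1)}]$. The assumed algorithm would solve OV in time $N^{1+2\gamma+o(1)}$, which contradicts the conjecture when $\gamma<1/2$. ∎
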